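\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The dual Smale mean value conjecture holds in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a complex polynomial of degree $d\ge2$ with $p(0)=0$ and $p'(0)\ne0$. In 2009 Dubinin and Sugawa, and independently Ng, conjectured that $|p(c)/(c\,p'(0))|\ge1/d$ at some critical point $c$ of $p$. We prove this for every $d$. We also show that the inequality can be made strict unless $p$ has only one critical point. The proof combines an area inequality for the two sides of a lemniscate with a new sharp reverse Julia inequality for finite Blaschke products.
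\end{abstract}

\maketitle

{\footnotesize\noindent\textbf{AI Disclosure.} This paper was written by an AI model. The proofs use no machine computation and have not been formally verified.\par}

\section{Introduction}

For a polynomial $p$ of degree $d\ge2$ with a simple zero at the origin, put
\[
S(p):=\min_{p'(c)=0}\left|\frac{p(c)}{c\,p'(0)}\right|,\qquad
D(p):=\max_{p'(c)=0}\left|\frac{p(c)}{c\,p'(0)}\right| .
\]
Smale's mean value problem \cite{Smale} asks how large $S(p)$ can be. Smale's conjecture $S(p)\le1$ is false (see \cite{AC}), and Goel \cite{Goel} has shown that Smale's bound $S(p)\le4$ is the best one valid in all degrees. The \emph{dual} problem asks how small $D(p)$ can be. If $p$ has only one critical point, as $(1+z)^d-1$ does, then $D(p)=1/d$. The dual Smale conjecture, due to Dubinin and Sugawa \cite{DS} and independently to Ng, says that no polynomial has a smaller value. Unlike Smale's conjecture, it is true.

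\begin{theorem}\label{thm:main}
For every $d\ge2$ and every such $p$ of degree $d$ we have $D(p)\ge1/d$. Equality holds if and only if $p$ has only one critical point.
\end{theorem}

By translation, it follows that for every polynomial $p$ of degree $d\ge 2$ and every noncritical point $z$ there is a critical point $c$ with
\[
|p'(z)|\le d\,\left|\frac{p(z)-p(c)}{z-c}\right| .
\]

\subsection*{Notation}
We write $\D$ for the unit disc, $\T$ for its boundary, and $\HH$ for the \emph{right} half-plane. The hyperbolic distance of curvature $-1$ in a domain $\Omega$ is $\dist_\Omega$. Sums over critical points and over preimages count multiplicity.

Let $\Omega$ be a simply connected domain which, near a boundary point $z_0$, is one side of an analytic arc. Let $f$ have a simple pole at $z_0$, and suppose that $\phi:\Omega\to\HH$ is a conformal bijection with $\phi-f$ bounded near $z_0$. We call $\re\phi$ the \emph{kernel of $\Omega$ at $z_0$ with pole $f$}. It is a normalized Poisson kernel, and it has two standard properties.
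\begin{itemize}
\item[(K1)] For fixed $z_0$ and $f$, the kernel increases with the domain, by Julia's lemma. If $\Omega_j$ increases to $\Omega$, the kernels $h_j$ converge to the kernel $h$ of $\Omega$. Indeed, the limit is a positive harmonic minorant of $h$, hence a multiple of $h$, and it is at least $h_1$.
\item[(K2)] Let $W:\Omega\to\Omega^*$ be proper, holomorphic, and conformal at $z_0$. If $h^*$ is the kernel of $\Omega^*$ at $W(z_0)$ with pole $f$, and $h$ is the kernel of $\Omega$ at $z_0$ with pole $f\circ W$, then $\sum_{W(z)=w}h(z)=h^*(w)$.
\end{itemize}
To see (K2), note that in the two half-plane coordinates $W$ takes the form
\begin{equation}\label{eq:pick}
F(\zeta)=\zeta+i\tau+\sum_j\frac{m_j}{\zeta-is_j}\qquad(m_j>0,\ \tau,s_j\in\R),
\end{equation}
and that the solutions of $F(\zeta)=w$ add up to $w$ plus an imaginary constant.

\subsection*{Earlier work}
Dubinin and Sugawa \cite{DS} proved $D(p)\ge1/(d\,4^d)$. This was raised to $4^{-d}$ in \cite{NZ}. Dubinin's finite-increment theorem \cite{Dubinin} gives $d^{-2}$, and Jatar and Ng \cite{JN1} obtained $(d-\frac12)^{1/d}d^{-2}$. The conjecture follows from work of Tischler \cite{Tischler} for $d\le4$ and for conservative polynomials. Hinkkanen, Kayumov and Khammatova \cite{HKK1,HKK2} proved it for $d=5,6,7$ by using a critical point of least modulus. Further special classes are treated in \cite{Tang,KK}.

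Several ingredients of our proof are borrowed. The largest disc on which $p^{-1}$ has a branch fixing $0$ is Smale's starting point. Near the origin we regard $p$ as a pair, made of a univalent map and a map of the disc, as is done in \cite{JN2,Goel}. Those papers choose the two members of the pair, whereas we estimate them. Lemma~\ref{lem:area} is a boundary form of Lavrentiev's inequality for disjoint domains, proved by the area method (see \cite{Lebedev}). Comparing the two sides of a curve to bound a derivative is also familiar from estimates for multipliers of fixed points \cite{Pommerenke}. Lemma~\ref{lem:flow} combines Loewner's variation with the extremal property of the Bernstein--Szeg\H{o} polynomials \cite[Section~2.6]{Szego}.

\subsection*{The idea of the proof}
Let $p'(0)=1$. Let $U$ be the component of $\{|p-R|<R\}$ with $0$ on its boundary, and let $h$ be its kernel at $0$ with pole $2R/z$. For $R$ in a suitable range we bound $h$ at critical points from both sides.

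The upper bound comes from the position of $U$ in the plane. It reads $h(z)=e^{-\delta(z)}dR^2/|z|^2$ with $\delta(z)\ge0$. Moreover, the deficit $\delta$ cannot be small at two critical points whose critical values are far apart.

The lower bound uses only the covering $W=p/(2R-p):U\to\HH$. It gives a critical point $c$ with $h(c)\re W(c)\ge1/d$. We find $c$ by pushing the boundary of $\HH$ to the right until the pole of the kernel runs into a critical point. The kernel blows up there, and a differential inequality shows that this needs a large initial value at some critical point.

With $x=\log\bigl(|p(c)|/(2R-|p(c)|)\bigr)$, the two bounds give
\[
d^2\,|p(c)/c|^2\ \ge\ e^{\delta(c)}/\cosh^2(x/2).
\]
There is no loss when $|p(c)|=R$. To handle other critical values we vary $R$, and use the two-point restriction on $\delta$ to make the deficit pay for the loss. Critical values very close to $0$ are discarded at a small cost by a Harnack inequality.

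This argument proves a slightly stronger statement. Let $r(p)$ be the radius of the largest disc about $0$ on which $p^{-1}$ has a branch fixing $0$.

\begin{theorem}\label{thm:general}
Let $p$ have degree $d$ and at least two distinct critical points, with $p(0)=0$ and $p'(0)=1$. Then some critical point $c$ satisfies
\[
|p(c)|<2r(p)\qquad\text{and}\qquad |c|<d\,\min\{|p(c)|,\,r(p)\}.
\]
\end{theorem}

\section{From polynomials to kernels}

In this section $p$ has degree $d\ge 2$, $p(0)=0$ and $p'(0)=1$. For $R>0$ let $\Delta_R:=\{v:|v-R|<R\}$, and let $U_R$ be the component of $p^{-1}(\Delta_R)$ with $0$ on its boundary. It is simply connected by the maximum principle. Let $h_R$ be its kernel at $0$ with pole $2R/z$, and define the \emph{deficit}
\begin{equation}\label{eq:deficit}
\delta_R(z):=\log\frac{dR^2}{|z|^2\,h_R(z)}\qquad(z\in U_R).
\end{equation}

\begin{proposition}\label{prop:deficit}
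\leavevmode
\begin{enumerate}
\item[(a)] $\delta_R\ge0$. If $\delta_R$ vanishes somewhere, then $p$ has only one critical point.
\item[(b)] Any two critical points $c,c'\in U_R$ satisfy
\[
\sqrt{\delta_R(c)}+\sqrt{\delta_R(c')}\ \ge\ \sqrt{\dist_{\Delta_R}(p(c),p(c'))}.
\]
\end{enumerate}
\end{proposition}

The proof rests on the next lemma. Write $\|\chi\|^2:=\frac1\pi\int_\HH|\chi'|^2$, where the integral is with respect to area.

\begin{lemma}\label{lem:area}
Let $\Phi,\Psi$ be univalent on $\HH$, with $\Phi(\HH)$ and $-\Psi(\HH)$ disjoint. Suppose that $\Phi(\zeta)-\zeta$ and $\Psi(\zeta)-\zeta$ are bounded on $\HH$ and extend holomorphically to $\infty$, and that $\Psi(\omega)=0$ for some $\omega\in\HH$. For $\alpha\in\HH$ put $\chi_\alpha(\zeta):=\log\bigl(\Phi(\zeta)/(\zeta+\bar\alpha)\bigr)$, with $\chi_\alpha(\infty)=0$. Then
\[
\|\chi_\alpha\|^2\ \le\ \log\frac{|\Phi(\alpha)|^2}{4\re\alpha\,\re\omega}.
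\]
\end{lemma}

\begin{proof}
Put $\psi(\zeta):=\log(\Psi(\zeta)/(\zeta-\omega))$, with $\psi(\infty)=0$. The function $\Phi$ is bounded away from $0$, so univalence shows that $\chi_\alpha$ and $\psi$ have finite norm. If $\chi$ is either of them and $u\in\HH$, then
\begin{equation}\label{eq:repro}
\frac1\pi\int_\HH\frac{\chi'(\zeta)}{\bar\zeta+u}=\frac1\pi\int_\HH\frac{\chi'(\zeta)}{\bar\zeta-\bar u}=-\chi(u).
\end{equation}
For the first integral, integrate the Bergman formula $\chi'(u)=\frac1\pi\int\chi'(\zeta)(\bar\zeta+u)^{-2}$ from $u$ to $\infty$. In the variable $z=(\zeta-u)/(\zeta+\bar u)$, the two integrals differ by the integral over $\D$ of a holomorphic function divided by $\bar z$, which is $0$.

Polar coordinates about $-\bar u$ give $\frac1\pi\int_{\HH\cap\rho\D}|\zeta+\bar u|^{-2}=\log(\rho/(2\re u))+o(1)$ as $\rho\to\infty$. Now insert $\Phi'/\Phi=\chi_\alpha'+1/(\zeta+\bar\alpha)$ and $\Psi'/\Psi=\psi'+1/(\zeta-\omega)$, expand the squares, and use \eqref{eq:repro}. As $\rho\to\infty$ and $\varepsilon\to0$,
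\begin{align*}
\frac1\pi\int_{\HH\cap\rho\D}\Bigl|\frac{\Phi'}{\Phi}\Bigr|^2
&=\|\chi_\alpha\|^2-2\log\frac{|\Phi(\alpha)|}{2\re\alpha}+\log\frac{\rho}{2\re\alpha}+o(1),\\
\frac1\pi\int_{\HH\cap\rho\D,\ |\zeta-\omega|>\varepsilon}\Bigl|\frac{\Psi'}{\Psi}\Bigr|^2
&=\|\psi\|^2+2\log\frac{\rho}{\varepsilon|\Psi'(\omega)|}-\log\frac{\rho}{2\re\omega}+o(1).
\end{align*}
The left sides are the integrals of $1/(\pi|w|^2)$ over the images under $\Phi$ and $-\Psi$. These images are disjoint subsets of an annulus $(1-o(1))\,\varepsilon|\Psi'(\omega)|<|w|<\rho+O(1)$. So the left sides add up to at most $2\log\bigl(\rho/(\varepsilon|\Psi'(\omega)|)\bigr)+o(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deficit}]
Let $U^*$ be the component containing $\infty$ of the complement of $\overline{U_R}$ in the sphere. It is simply connected and contains the connected set $\{|p-R|>R\}$. Let $\phi:U_R\to\HH$ and $\phi^*:U^*\to\HH$ be conformal bijections with $\phi-2R/z$ and $\phi^*+2R/z$ bounded near $0$. They extend across the boundary near $0$ by reflection. So Lemma~\ref{lem:area} applies to
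\[
\Phi:=2R/\phi^{-1},\qquad \Psi:=-2R/(\phi^*)^{-1},\qquad \omega:=\phi^*(\infty).
\]
The Green function of $U^*$ with pole at $\infty$ is $\log|(\phi^*+\bar\omega)/(\phi^*-\omega)|$. It is at least $\frac1d\log|p/R-1|$, the Green function of $\{|p-R|>R\}$. At $z=-s$, as $s\downarrow0$, these two functions are asymptotic to $s\re\omega/R$ and $s/(dR)$. Hence $\re\omega\ge1/d$, and the lemma gives
\begin{equation}\label{eq:norm}
\|\chi_{\phi(z)}\|^2\le\delta_R(z)\qquad(z\in U_R).
\end{equation}

(a) By \eqref{eq:norm}, $\delta_R\ge0$. If $\delta_R(z)=0$, then $\Phi$ is a translation and $U_R$ is a disc, with centre $z_0$ say. Then $(p-R)/R$ is a Blaschke product for this disc with no finite pole, so it is a multiple of $(z-z_0)^d$.

(b) Put $\alpha:=\phi(c)$, $\alpha':=\phi(c')$ and $L:=\dist_{U_R}(c,c')$. The difference $\chi_\alpha-\chi_{\alpha'}$ equals $\log\bigl((\zeta+\overline{\alpha'})/(\zeta+\bar\alpha)\bigr)$. By \eqref{eq:repro},
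\[
\|\chi_\alpha-\chi_{\alpha'}\|^2=\log\frac{|\alpha+\overline{\alpha'}|^2}{4\re\alpha\,\re\alpha'}=2\log\cosh(L/2).
\]
Let $m$ be the hyperbolic midpoint of $c$ and $c'$. Schwarz's lemma for a double zero gives
\[
\tanh\bigl(\tfrac12\dist_{\Delta_R}(p(c),p(m))\bigr)\le\tanh^2(L/4),
\]
that is, $\dist_{\Delta_R}(p(c),p(m))\le\log\cosh(L/2)$. The same holds for $c'$. So $\dist_{\Delta_R}(p(c),p(c'))\le\|\chi_\alpha-\chi_{\alpha'}\|^2$. Now apply the triangle inequality and \eqref{eq:norm}.
\end{proof}

\section{The moving half-plane}\label{sec:flow}

In this section and the next, $W:\D\to\HH$ is a proper holomorphic map of degree $k\ge2$. Thus $W$ is rational, with $k-1$ critical points in $\D$ and none on $\T$. Let $a\ge0$ and $b>0$, and let $E$ be the open disc with diameter $[-a,b]$. We assume that $W^{-1}$ has a branch $G$ on $E\cap\HH$. This branch extends continuously to the closure, and we assume that $c_1:=G(b)$ is a critical point.

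For $0\le\sigma<b$ put $t:=b-\sigma$. Let $\Omega_\sigma$ be the component of $\{\re W>\sigma\}$ containing $c_1$; it is simply connected. Let $y_\sigma$ be its kernel at $G(\sigma)$ with pole $1/(W-\sigma)$, extended by $0$ outside $\Omega_\sigma$. We need three lemmas about $y_\sigma$.

\begin{lemma}\label{lem:flow}
If $\sigma$ is not the real part of a critical value of $W$, then
\[
\frac{\partial}{\partial\sigma}\log y_\sigma(z)\ \le\ y_\sigma(z)+\sum_{W'(c)=0}y_\sigma(c)\qquad(z\in\Omega_\sigma).
\]
\end{lemma}

\begin{proof}
Let $l$ be the degree of $W$ on $\Omega_\sigma$. Write $y_\sigma=\re\phi$ with $\phi:\Omega_\sigma\to\HH$ conformal, and choose the imaginary constant in $\phi$ so that $1/(W-\sigma)=F\circ\phi$, with $F$ as in \eqref{eq:pick} and $\tau=0$. Near the given $\sigma$ the boundaries $\partial\Omega_\sigma$ form a smooth family of analytic Jordan curves. Hence $\phi$ and the numbers $m_j,s_j$ depend smoothly on $\sigma$. Let a dot denote $\partial/\partial\sigma$, and put $V:=\dot\phi\circ\phi^{-1}$. Differentiating $F\circ\phi=1/(W-\sigma)$ gives
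\[
V=(F^2-\dot F)/F'.
\]
So $V$, which is holomorphic on $\HH$, is rational, has no finite pole on $i\R$, and equals $\zeta^2+O(1)$ at $\infty$.

For real $s$ write $F(is)=iP(s)/Q(s)$, with $P,Q$ real and monic of degrees $l,l-1$. Then
\[
F'(is)=\frac{P'Q-PQ'}{Q^2}=\frac{|C(s)|^2}{Q(s)^2},\qquad C(s):=\prod_c\bigl(s+i\phi(c)\bigr),
\]
where $c$ runs over the $l-1$ critical points in $\Omega_\sigma$. Since $\dot F(is)$ is imaginary, $\re V(is)=-P^2/|C|^2$.

Write $\phi(z)=y+i\eta$ and put $A(s):=C(s)(s+i\phi(z))$. Integrals over $\R$ below are principal values at $\infty$. Apply Poisson's formula to the bounded function $\re(V(\zeta)-\zeta^2)$, and use
\[
\frac y\pi\int_\R\Bigl(\frac{s^2}{(s-\eta)^2+y^2}-1\Bigr)ds=\eta^2-y^2 .
\]
The result is
\[
\frac{\dot y}{y}=\frac{\re V(\phi(z))}{y}=\frac1\pi\int_\R\Bigl(1-\frac{P^2}{|A|^2}\Bigr)ds .
\]
Let $A^*(s):=\overline{A(\bar s)}$. On $\R$ we have $P^2\ge2P\re A-(\re A)^2$, and so
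\[
1-\frac{P^2}{|A|^2}\ \le\ \re H,\qquad H:=\frac32-\frac{2P}{A}+\frac{A^*}{2A}.
\]
The zeros of $A$ lie in the lower half-plane, and their imaginary parts add up to $-Y$, where $Y:=y_\sigma(z)+\sum_cy_\sigma(c)$. Hence $H$ is holomorphic on the closed upper half-plane, and $H(s)=\mu/s+O(s^{-2})$ with $\im\mu=2Y-Y=Y$. Closing the contour gives $\int_\R H=-i\pi\mu$, whose real part is $\pi Y$.
\end{proof}

The second lemma is a Harnack inequality that does not involve the number of critical points.

\begin{lemma}\label{lem:harnack}
For $\sigma>-a$ define $\varphi=\varphi(\sigma)\in(0,\pi/2)$ by $\sin^2\varphi=t/(a+b)$. If $c$ is a critical point, then $(\varphi\sin\varphi)^2\,y_\sigma(c)$ is a nonincreasing function of $\sigma$. In particular, if $a>0$ and $\varphi_0:=\arctan\sqrt{b/a}$, then
\[
y_\sigma(c)\le(1-\sigma/b)^{-1-(\tan\varphi_0)/\varphi_0}\,y_0(c).
\]
\end{lemma}

\begin{proof}
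Let $E_\sigma:=E\cap\{\re w>\sigma\}$, and let $m_\sigma$ be its kernel at $\sigma$ with pole $1/(w-\sigma)$. Transplant $m_\sigma$ by $G$ and extend it by $0$ to $\Omega_\sigma$. Subtracting this function from $y_\sigma$ cancels the pole and leaves a superharmonic function with boundary values $0$, which is a Green potential. A critical point $c\in\Omega_\sigma$ is not in $G(E_\sigma)$, so
\[
y_\sigma(c)=\frac1{2\pi}\int_{\partial E\cap\{\re w>\sigma\}}g_\sigma(c,G(w))\,\frac{\partial m_\sigma}{\partial n}(w)\,|dw| .
\]
Here $g_\sigma$ is the Green function of $\Omega_\sigma$ and $n$ is the inner normal. Both $g_\sigma$ and the arc of integration decrease with $\sigma$. It remains to show that $(\varphi\sin\varphi)^2\,\partial m_\sigma/\partial n$ is nonincreasing at each point of the arc.

Use the coordinate $\lambda:=(b-w)/(w+a)$, which does not depend on $\sigma$. The function $\zeta:=\arctan(\lambda/\tan\varphi)$ maps $E_\sigma$ onto the strip $0<\re\zeta<\varphi$. It sends the circular arc to $i\R$ and the point $\sigma$ to $\varphi$, where $d\zeta/dw=-1/((a+b)\sin\varphi\cos\varphi)$. Therefore
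\[
m_\sigma=\frac{\pi}{2(a+b)\,\varphi\sin\varphi\cos\varphi}\,\re\tan\frac{\pi\zeta}{2\varphi}.
\]
At the point $\lambda=i\tan\varphi\,\tanh s$ of the arc, the normal derivative in the $\lambda$-plane is
\[
\frac{\pi^2}{4(a+b)(\varphi\sin\varphi)^2}\cdot\frac{\cosh^2s}{\cosh^2\bigl(\pi s/(2\varphi)\bigr)} .
\]
Fix $\lambda$ and increase $\sigma$. Then $\varphi$ decreases and $|s|$ does not decrease. Since $\pi/(2\varphi)>1$, neither change increases the last factor.

The final claim follows because $d\log(\varphi\sin\varphi)^2/d\log t=1+(\tan\varphi)/\varphi$, which increases with $\varphi$, and $\varphi\le\varphi(0)=\varphi_0$.
\end{proof}

\begin{lemma}\label{lem:bounds}
\leavevmode
\begin{enumerate}
\item[(a)] If $\sigma>0$ and $c\in\Omega_\sigma$ is a critical point, then $y_\sigma(c)\le\dfrac{\re W(c)-\sigma}{2t\min\{t,\sigma\}}$.
\item[(b)] If $t$ is small, then $y_\sigma(c_1)\ge1/(2kt)$.
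\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $u:=W(c)-\sigma$ and $\rho^2:=t\min\{t,\sigma\}$. By (K2), the values of $y_\sigma$ on the fibre through $c$ add up to $\re(1/u)$, and $c$ is counted at least twice. If $|u|\ge\rho$, this gives $2y_\sigma(c)\le\re u/\rho^2$.

Suppose that $|u|<\rho$. Since $\rho\le t$ and $\rho^2\le t\sigma$, the half-disc $\{|w-\sigma|<\rho,\ \re w>\sigma\}$ lies in $E$. Its kernel at $\sigma$ takes the value $\re(1/u-u/\rho^2)$ at $W(c)$. By (K1), the noncritical point $G(W(c))$ contributes at least this much to the sum. So again $2y_\sigma(c)\le\re u/\rho^2$.

(b) For small $t$, the component of $\{|W-b|<t\}$ containing $c_1$ has $G(\sigma)$ on its boundary and contains no other preimage of $b$. The kernel of the disc $\{|w-b|<t\}$ at $\sigma$ equals $1/(2t)$ at the centre. Apply (K2) and then (K1).
\end{proof}

\section{A critical point where the kernel is large}

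We keep the assumptions of Section~\ref{sec:flow}.

\begin{proposition}\label{prop:heavy}
Some critical point $c\in\D$ of $W$ satisfies $y_0(c)\,\min\{\re W(c),\,b\}\ge1/k$.
\end{proposition}

By Lemma~\ref{lem:flow}, a critical point $c$ adds to the growth of the kernel only until $\sigma$ reaches $\re W(c)$. We give each critical point a budget for its total contribution (Step~1). The term $y_\sigma(z)$ in Lemma~\ref{lem:flow} threatens to overspend this budget, but Lemma~\ref{lem:bounds}(a) saves at least as much shortly before the point leaves $\Omega_\sigma$ (Steps~2 and~3). With all budgets kept, the kernel at $c_1$ stays below the bound of Lemma~\ref{lem:bounds}(b) (Step~4).

\begin{proof}
Dividing $W$ by $b$, we may assume that $b=1$, so $t=1-\sigma$. List the $k-1$ critical points with multiplicity, and put $\ell_c:=\min\{\re W(c),1\}$. Suppose that $k\,y_0(c)\,\ell_c<1$ for all $c$.

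By Lemma~\ref{lem:harnack}, each function $\sigma\mapsto y_\sigma(c)$ is, on $(0,1)$, a smooth positive function times a nonincreasing one. It is smooth near $0$. So it is locally bounded, and the bound for its derivative from Lemma~\ref{lem:flow} holds in the sense of distributions. We may therefore compare it with solutions of differential equations across the finitely many exceptional values of $\sigma$.

\emph{Step 1: the budgets.} Define functions $q_c$ and $N$ on $[0,1)$ by the system
\[
q_c(0)=1,\qquad q_c'=-\max\{N\,y_\sigma(c),\ q_c/t\},\qquad N:=t+\sum_cq_c ,
\]
which is Lipschitz in the unknowns. Put $\beta_c:=N\,y_\sigma(c)$ and $\kappa:=N/t$. Each $q_c/t$ is nonincreasing. Hence $q_c\le t$, and $\kappa$ is nonincreasing with $\kappa(0)=k$. Also $N'\le-1-N\sum_cy_\sigma(c)$. So, as long as $N>0$, Lemma~\ref{lem:flow} gives
\begin{equation}\label{eq:beta}
\beta_c'\ \le\ \frac{\beta_c(\beta_c-1)}{\kappa t},\qquad \beta_c(0)<\frac1{\ell_c}.
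\end{equation}

We claim that all the $q_c$ stay positive. Suppose not, let $\sigma_1<1$ be the first time at which one of them vanishes, and fix $c$ with $q_c(\sigma_1)=0$. On $[0,\sigma_1]$ we have $\kappa\ge1$. Put $\ell:=\ell_c$. If $\ell=1$, then $\beta_c<1$ by \eqref{eq:beta}, so $q_c'\ge-1$ and $q_c\ge t>0$. Hence $\ell<1$. For $\sigma\ge\ell$ we have $y_\sigma(c)=0$, so a positive value of $q_c/t$ would remain constant. Hence $\sigma_1\le\ell$.

\emph{Step 2: a majorant for $\beta_c$.} In Steps 2 and 3, replace $\kappa$ by the constant $\kappa(\sigma_1)$ on $[\sigma_1,\ell]$. Put
\[
s:=\frac{\ell-\sigma}{t}=1-\frac{1-\ell}{t},\qquad \nu:=\min\{1,\sigma/t\}.
\]
Lemma~\ref{lem:bounds}(a) says that $\beta_c\le\kappa s/(2\nu)$ on $(0,\sigma_1]$. The right side decreases continuously from $+\infty$ to $0$ on $(0,\ell]$. Let $\sigma_0\in(0,\ell)$ be the point where it equals $1$, and let $t_0,s_0,\nu_0,\kappa_0$ be the values there. Define
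\[
\Gamma:=\frac{1}{1-(1-\ell)\,t^{-1/\kappa_0}}\quad\text{on }[0,\sigma_0],\qquad
\Gamma:=\frac{s}{s_0}\quad\text{on }(\sigma_0,\ell].
\]
On the first interval $\Gamma$ increases from $1/\ell$ and solves $\Gamma'=\Gamma(\Gamma-1)/(\kappa_0t)$, while $\kappa\ge\kappa_0$. On the second interval $\kappa s/(2\nu)\le s/s_0$, because $\kappa/\nu$ is nonincreasing. With \eqref{eq:beta}, this shows that $\beta_c\le\Gamma$ on $[0,\sigma_1]$.

\emph{Step 3: the integral of $\Gamma$ is less than $1$.} Put
\[
J:=\frac1{\kappa_0}\int_{t_0}^1t^{-1/\kappa_0}\,dt,\qquad Z:=\ell-\sigma_0-(1-\ell)J .
\]
On $[0,\sigma_0]$ we have $s\Gamma\le1$, since $\kappa_0\ge1$. Therefore
\[
(\ell-\sigma)\,\Gamma'=s\,\Gamma^2\,\frac{(1-\ell)\,t^{-1/\kappa_0}}{\kappa_0}\ \le\ \Gamma(\sigma_0)\,\frac{(1-\ell)\,t^{-1/\kappa_0}}{\kappa_0},
\]
and integration by parts gives
\begin{equation}\label{eq:first}
\int_0^{\sigma_0}\Gamma\,d\sigma\ \le\ 1-\Gamma(\sigma_0)\,Z .
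\end{equation}
On the second interval we integrate exactly, and then use $\log\frac1{1-s_0}\ge\frac{2s_0}{2-s_0}$ and $s_0=2\nu_0/\kappa_0$:
\[
\int_{\sigma_0}^\ell\Gamma\,d\sigma=\ell-\sigma_0-(1-\ell)\Bigl(\frac1{s_0}\log\frac1{1-s_0}-1\Bigr)\ \le\ \ell-\sigma_0-(1-\ell)\frac{\nu_0}{\kappa_0-\nu_0}.
\]
Note that $\kappa_0>2\nu_0$, as $s_0<1$. If $\nu_0=1$, then extending the integral for $J$ down to $0$ gives $J\le1/(\kappa_0-1)$. If $\nu_0=\sigma_0/t_0$, then $t^{-1/\kappa_0}\le1/t_0$ gives $J\le\nu_0/\kappa_0$. In both cases $J\le\nu_0/(\kappa_0-\nu_0)$, so $0<\int_{\sigma_0}^\ell\Gamma\le Z$. Since $\Gamma(\sigma_0)>1$, adding \eqref{eq:first} gives $\int_0^\ell\Gamma<1$.

Now put $I(\sigma):=\int_\sigma^\ell\Gamma$. On the first interval $q_c/t\le1\le\Gamma$. On the second, $\Gamma$ decreases, so $I/t\le\Gamma$. Hence on $[0,\sigma_1]$, as long as $q_c>I$,
\[
(q_c-I)'=\Gamma-\max\{\beta_c,\,q_c/t\}\ \ge\ -(q_c-I)/t .
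\]
Since $q_c(0)=1>I(0)$, we get $q_c(\sigma_1)>I(\sigma_1)\ge0$. This contradiction proves the claim of Step~1.

\emph{Step 4: conclusion.} We now have $1\le\kappa\le k$ on $[0,1)$, and \eqref{eq:beta} holds there. Let $\beta:=\beta_{c_1}$. Since $\ell_{c_1}=1$, we have $\beta\le\beta(0)<1$ and $\beta'\le-(1-\beta(0))\beta/(kt)$. So $\beta\to0$ as $\sigma\to1$. But Lemma~\ref{lem:bounds}(b) gives $\beta\ge t\,y_\sigma(c_1)\ge1/(2k)$ for small $t$, a contradiction.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $g$ be the branch of $p^{-1}$ fixing $0$ on the disc of radius $r(p)$. It extends continuously to the closed disc, and by maximality it sends some boundary point to a critical point. Replacing $p$ by $p(\alpha z)/\alpha$, we may assume that $r(p)=1$ and that $g(1)$ is critical. Suppose that the theorem fails, so that
\begin{equation}\label{eq:hyp}
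|c|\ \ge\ d\,r_c,\qquad r_c:=\min\{|p(c)|,1\},
\end{equation}
for every critical point $c$ with $|p(c)|<2$. We shall find a point where some $\delta_R$ vanishes. This contradicts Proposition~\ref{prop:deficit}(a).

\emph{Step 1: two inequalities.} Let $\frac58\le R\le1$ and $b:=1/(2R-1)\in[1,4]$. For a critical point $c\in U_R$ put
\[
\xi_c:=\frac{r_c}{2R-r_c}\in(0,b],\qquad x_c:=\log\xi_c,\qquad \delta_c:=\delta_R(c).
\]
On $\Delta_R$, the gradient of $\log\bigl(|v|/(2R-|v|)\bigr)$ has length $2R/(R^2-(R-|v|)^2)$. This is at most the hyperbolic density $2R/(R^2-|v-R|^2)$. Truncating $|v|$ at $1$ preserves this Lipschitz bound. So Proposition~\ref{prop:deficit}(b) gives the first inequality:
\begin{equation}\label{eq:two}
\sqrt{\delta_c}+\sqrt{\delta_{c'}}\ \ge\ \sqrt{|x_c-x_{c'}|}\qquad\text{for all critical points }c,c'\in U_R .
\end{equation}

Identify $U_R$ with $\D$ by a Riemann map, and put $W:=p/(2R-p)$. The map $v\mapsto v/(2R-v)$ sends $\Delta_R$ onto $\HH$, and the unit disc onto the disc with diameter $[-a,b]$, where $a:=1/(2R+1)$. So $g$ supplies the branch $G$ required in Section~\ref{sec:flow}, and $y_0=h_R$.

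Let $0\le\varepsilon<1$. Apply Proposition~\ref{prop:heavy} to $W-\varepsilon$ on $\Omega_\varepsilon$, again identified with $\D$, using the disc with diameter $[0,b-\varepsilon]$. The degree of this map is at most $d$, and $\min\{\re W(c),b\}\le\xi_c$. We obtain a critical point $c$ with
\[
d\,y_\varepsilon(c)\,(\xi_c-\varepsilon)\ge1 .
\]
Since $b/a=2b+1\ge3$, the angle $\varphi_0$ in Lemma~\ref{lem:harnack} exceeds $1$. That lemma and the inequality $(1-\varepsilon/b)^b\ge1-\varepsilon$ give
\[
y_\varepsilon(c)\le(1-\varepsilon)^{-\gamma}h_R(c),\qquad \gamma:=\frac{1+\sqrt{2b+1}}{b}.
\]
Here $\gamma<3$ always, and $\gamma=1$ when $R=\frac58$. Finally, \eqref{eq:deficit} and \eqref{eq:hyp} give $d\,h_R(c)\le e^{-\delta_c}(R/r_c)^2$, and $R/r_c=(1+\xi_c)/(2\xi_c)$. This yields the second inequality: \emph{for all such $R$ and $\varepsilon$, some critical point $c\in U_R$ satisfies}
\begin{equation}\label{eq:key}
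e^{\delta_c}\ \le\ (1-\varepsilon)^{-\gamma}\,\frac{(\xi_c-\varepsilon)(1+\xi_c)^2}{4\xi_c^2}.
\end{equation}
The degree no longer appears in \eqref{eq:two} or \eqref{eq:key}.

\emph{Step 2: the choice of $R$.} Let $\mathcal R_\pm$ be the set of $R\in[\frac58,1]$ for which some critical point $c\in U_R$ has $\delta_c<\pm x_c/2$. The domain $U_R$ is the increasing union of the $U_{R'}$ with $R'<R$. By (K1), $h_R(c)/R$ is nondecreasing and left-continuous in $R$. So $\delta_R(c)$ is upper semicontinuous, and both sets are open in $[\frac58,1]$.

They are also disjoint. If $\delta_c<x_c/2$ and $\delta_{c'}<-x_{c'}/2$, then
\[
\bigl(\sqrt{\delta_c}+\sqrt{\delta_{c'}}\bigr)^2\le2\delta_c+2\delta_{c'}<x_c-x_{c'},
\]
contrary to \eqref{eq:two}. Moreover $1\notin\mathcal R_+$, because all $x_c\le0$ when $R=1$. By connectedness, either some $R$ lies in neither set, or $\mathcal R_+$ is empty. So one of the following holds.
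\begin{itemize}
\item[(A)] For some $R$, every critical point in $U_R$ has $\delta_c\ge|x_c|/2$.
\item[(B)] For $R=\frac58$, every critical point in $U_R$ has $\delta_c\ge x_c/2$.
\end{itemize}

\emph{Step 3: case \textup{(A)}.} Call a critical point $c\in U_R$ \emph{low} if $\xi_c\le\frac19$. Let $\varepsilon$ be the least nonnegative number such that
\begin{equation}\label{eq:low}
\xi_c-\varepsilon\le3\xi_c^2e^{\delta_c}\qquad\text{for all low }c .
\end{equation}
Since $e^{\delta_c}\ge\xi_c^{-1/2}$, we have $\varepsilon\le\max_{\xi>0}(\xi-3\xi^{3/2})=\frac4{243}<\frac1{60}$. Hence
\[
\theta:=-\gamma\log(1-\varepsilon)\le3.1\,\varepsilon<0.052 .
\]
Let $c$ satisfy \eqref{eq:key} for this $\varepsilon$. If $c$ were low, \eqref{eq:key} and \eqref{eq:low} would give $1\le e^\theta\cdot\frac34(\frac{10}9)^2=\frac{25}{27}e^\theta$. This is false, as $\log\frac{27}{25}>0.07$. So $|x_c|\le\log9$, and \eqref{eq:key} gives
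\begin{equation}\label{eq:cosh}
|x_c|/2\ \le\ \delta_c\ \le\ \theta+2\log\cosh(x_c/2).
\end{equation}
The function $x/2-2\log\cosh(x/2)$ is concave. It equals $\log\frac{27}{25}$ at $x=\log9$. It is at least $\frac1{16}-\frac1{256}>0.058$ at $x=\frac18$, because $2\log\cosh(x/2)\le x^2/4$. So it exceeds $\theta$ between these two points, and \eqref{eq:cosh} forces $|x_c|<\frac18$. Then $x_c^2/4\le\delta_c/16$, and \eqref{eq:cosh} gives
\begin{equation}\label{eq:upper}
\delta_c\le\tfrac{16}{15}\,\theta\le3.4\,\varepsilon .
\end{equation}

Suppose that $\varepsilon>0$. Then equality holds in \eqref{eq:low} for some low point $c'$. With $X:=-x_{c'}\ge\log9$, this means that
\[
\delta_{c'}=X-\log3+\log(1-\varepsilon e^X)\ \le\ X-\log3-\varepsilon e^X .
\]
By \eqref{eq:two}, and since $\log3-\frac18>0.97$,
\[
\sqrt{\delta_c}\ \ge\ \sqrt{X-\tfrac18}-\sqrt{\delta_{c'}}\ \ge\ \frac{0.97+\varepsilon e^X}{2\sqrt X}.
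\]
By the inequality of arithmetic and geometric means,
\[
\delta_c\ \ge\ 0.97\,\varepsilon\,\frac{e^X}{X}\ \ge\ 0.97\,\varepsilon\,\frac{9}{\log9}\ >\ 3.9\,\varepsilon ,
\]
contrary to \eqref{eq:upper}. So $\varepsilon=0$, and \eqref{eq:upper} gives $\delta_c=0$.

\emph{Step 4: case \textup{(B)}.} Here $b=4$ and $\gamma=1$. Take $\varepsilon=\frac19$, let $c$ satisfy \eqref{eq:key}, and write $\xi:=\xi_c$. Then
\[
e^{\delta_c}\ \le\ \frac{(9\xi-1)(1+\xi)^2}{32\xi^2}\ =\ 1+(\xi-1)\frac{(3\xi-1)^2}{32\xi^2}.
\]
If $1<\xi\le4$, the right side is less than $1+(\xi-1)/3\le\sqrt\xi$, contrary to (B). So $\xi\le1$. Then the right side is at most $1$, and $\delta_c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $p'(0)=1$. If $p$ has only one critical point $c$, then $p'(z)=(1-z/c)^{d-1}$, so $p(c)=c/d$ and $D(p)=1/d$. Otherwise Theorem~\ref{thm:general} gives $D(p)>1/d$.
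\end{proof}

\section{Remarks}

\begin{remark}[A reverse Julia inequality]
Let $B$ be a finite Blaschke product of degree $k\ge2$, and let $\zeta\in\T$. Then some critical point $c\in\D$ of $B$ satisfies
\[
\frac{|B'(\zeta)|}{k}\cdot\frac{|\zeta-c|^2}{1-|c|^2}\ \le\ \frac{|B(\zeta)-B(c)|^2}{1-|B(c)|^2}\ \le\ |B'(\zeta)|\,\frac{|\zeta-c|^2}{1-|c|^2}.
\]
The right inequality is Julia's, and holds at every point of $\D$. The left one is an equality for $B(z)=z^k$. To prove it, rotate so that $\zeta=B(\zeta)=1$, and put $F:=(1+B)/(1-B)$. The branch of $F^{-1}$ sending $\infty$ to $1$ extends to a largest half-plane $\{\re w>1/b\}$, where $0<b<\infty$ since $k\ge 2$. It sends some boundary point $1/b+i\tau$ to a critical point. Apply Proposition~\ref{prop:heavy} to $W:=1/(F-i\tau)$, with $a=0$. Here $y_0(z)=(1-|z|^2)/(|B'(1)|\,|1-z|^2)$, and $\re W\le1/\re F=|1-B|^2/(1-|B|^2)$.
\end{remark}

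\begin{remark}[Symmetric polynomials]\label{rem:sym}
Tang \cite{Tang} observed that the dual conjecture implies $D(p)\ge d^{-1/2}$ for odd polynomials, so this bound is now unconditional. The same argument gives $D(p)\ge d^{-1/m}$ when $p(z)=zQ(z^m)$ with $Q(0)=1$. Indeed, $uQ(u)^m$ has degree $d$, so it has a critical point $u$ with $|Q(u)|^m\ge1/d$. Then $Q(u)+muQ'(u)=0$, and any $m$-th root of $u$ is a critical point of $p$.
\end{remark}

\section{Discussion}

Theorem~\ref{thm:main} determines the least value of $D(p)$, and all extremal polynomials, in each degree. For $S(p)$, by contrast, \cite{Goel} determines the supremum over all degrees, and the best constant in a given large degree is unknown. Two questions on the dual side remain.

\emph{What is the best constant for symmetric polynomials?} In the setting of Remark~\ref{rem:sym}, the polynomial with $p'(z)=(1-z^m)^{(d-1)/m}$ has $D(p)=\int_0^1(1-s^m)^{(d-1)/m}\,ds$. So the order $d^{-1/m}$ is right for fixed $m$. Kayumov and Khammatova \cite{KK} show that this example is extremal when the $m$-th powers of all critical points are real. Our bound does not decide whether it is extremal in general.

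\emph{Is there a sharp version for Blaschke products at an interior point?} Ng and Zhang \cite{NZ} study the largest value of $|B(c)/(c\,B'(0))|$ over the critical points $c\in\D$ of a Blaschke product $B$ with $B(0)=0$. Our proof of Proposition~\ref{prop:deficit} uses the fact that all poles of a polynomial lie at one point, and so it does not apply to that problem.

\end{document}
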